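\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\one}{\mathbf 1}\newcommand{\m}{\mathfrak m}\newcommand{\F}{\mathcal F}
\newcommand{\tO}{\widetilde O}\newcommand{\tw}{\widetilde\omega}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\wt}{wt}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Res}{Res}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Zhu's algebra, rationality and $C_2$-cofiniteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a finitely strongly generated vertex operator algebra of CFT type. If $V$ is quasi-lisse, we prove that $V/C_2(V)$ and $\gr A(V)$ agree up to nilpotents. It follows that a simple self-contragredient quasi-lisse $V$ is rational, and even regular, as soon as $A(V)$ is finite-dimensional and semisimple. For nonsimple $V$, no fixed $A_n(V)$ detects rationality. Without the quasi-lisse hypothesis, we prove that the trace functions are modular whenever $A(V)$ is finite-dimensional and semisimple, and that $V$ is $C_2$-cofinite whenever it is holomorphic.
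\end{abstract}
\maketitle

\section{Introduction}

Zhu's algebra $A(V)$ [Z] classifies the irreducible admissible modules of a vertex operator algebra $V$. Dong, Li and Mason [DLM1] extended it to a tower of algebras $A_n(V)$ and proved that $V$ is rational exactly when every $A_n(V)$ is finite-dimensional and semisimple. They also recorded the expectation that $A_0(V)=A(V)$ alone should suffice. The best result we know in this direction is due to McRae [Mc], who confirms it for simple, self-contragredient, $\mathbb N$-graded $V$ for which $R_V=V/C_2(V)$ is finite-dimensional. Zhu conjectured that this last condition, $C_2$-cofiniteness, holds for every rational $V$. His conjecture is known for classically free algebras [SZ], and for algebras of CFT type that are generated by $V_1$ or strongly generated by $V_2$ [SY].

Here we obtain $C_2$-cofiniteness as a conclusion. Throughout, $V$ is of CFT type and finitely strongly generated. It is \emph{quasi-lisse} [AK] if the Poisson variety $X_V=\operatorname{Specm}R_V$ has finitely many symplectic leaves; $C_2$-cofiniteness is the case where $X_V$ is a point. For quasi-lisse $V$ we show that the surjection $R_V\to\gr A(V)$ has nilpotent kernel (Theorem \ref{support}). Arakawa [A] conjectured an equality of varieties of this kind and proved it for admissible affine vertex algebras. As a consequence, if $V$ is quasi-lisse, simple and self-contragredient, then the single algebra $A(V)$ decides whether $V$ is rational, and rationality is equivalent to regularity (Theorem \ref{main}). Some restriction on $V$ is needed: for every $n$ there is a nonsimple $V$, not rational, with $A_n(V)$ semisimple (Proposition \ref{example}).

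Two further results need no hypothesis on $X_V$. The modular invariance theorems of [Z], [DLM3] and [Mi] assume $C_2$-cofiniteness, and those of [AK] and [AEL] assume that $V$ is quasi-lisse. We prove Zhu's modular invariance theorem for every $V$ whose algebra $A(V)$ is finite-dimensional and semisimple (Theorem \ref{modular}). From it we deduce Zhu's conjecture for holomorphic $V$ (Theorem \ref{holo}). This case lies outside [SZ], where it is shown that a nontrivial holomorphic $V$ is never classically free.

One would like to know that $\dim A(V)<\infty$ forces $C_2$-cofiniteness for every finitely strongly generated $V$. We do not prove this. Our results show that a counterexample must have $A(V)\ne\C$ and a Poisson bracket that is degenerate at every nonzero point of $X_V$.

Section 2 collects some residue identities. In Section 3 we complete $V$ at a symplectic point of $X_V$ and find a new grading on the completion. This step was suggested by the free field picture of [BMR]. The nonvanishing result proved there is an algebraic variant of the way twisted modules are obtained from modular invariance in [DLM3]. Section 4 draws the consequences for rationality. Section 5 treats trace functions, with growth estimates replacing Zhu's finiteness argument. Section 6 treats holomorphic algebras. It uses functionals on $R_V$, as in [L1], and plays null vectors against modular forms, in the spirit of [GK]. The growth estimates are proved in the Appendix; they are analogues of the energy bounds known for unitary algebras [CT].

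For weak, admissible and ordinary modules, and for regularity, we follow [DLM1] and [DLM2].

\section{The spaces $O(V)$ and $\tO(U)$}

Let $U$ be a $\Q$-graded vertex algebra with grading operator $H$ and translation operator $T$. Write $Y(a,z)=\sum a_{(n)}z^{-n-1}$. For homogeneous $a$, the mode $a_m=a_{(m+\wt a-1)}$ lowers degrees by $m$. Put $o(a)=a_0$ if $\wt a\in\Z$ and $o(a)=0$ otherwise. Put $Y[a,z]=Y(e^{zH}a,e^z-1)$, and for $f\in\C((z))$ set
$$a\la f\ra=\Res_zf(z)Y(a,z),\qquad a[f]=\Res_zf(z)Y[a,z].$$
In particular, $a[1]$ refers to the constant function $1$. We have $(Ta)\la f\ra=-a\la f'\ra$ and $((T+H)a)[f]=-a[f']$.

Let $\F$ be the space of rational functions of $e^z$ that have poles only at $e^z=1$ and vanish at $e^z=0$ and $e^z=\infty$. Set
$$g=\frac{e^z}{e^z-1},\qquad f_0=-g'=\frac{e^z}{(e^z-1)^2}.$$
Then $\F$ is spanned by $f_0$ and its derivatives. Following Huang [H], let $\tO(U)$ be the span of all $a\la f_0\ra b$, equivalently of all $a\la f\ra b$ with $f\in\F$, and put $a\bullet b=a\la g\ra b$.

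We recall some facts from [Z] and [H]. The pair $(V,Y[\ ,z])$ is a vertex operator algebra with conformal vector $\tw=\omega-c/24$. It is isomorphic to $(V,Y)$ by a map that preserves each $V_{\le d}$ and induces the identity on $V_{\le d}/V_{<d}$. Zhu's space $O(V)$ is spanned by the $a[f]b$ with $f\in\F$. His product is $a*b=a[g]b$, and $a*b-b*a\equiv a[1]b$ modulo $O(V)$. It follows that the class of $v\in V_d$ lies in the kernel of the natural surjection $R_V\to\gr A(V)$ if and only if $v\in\tO(V)+V_{<d}$.

The Jacobi identity gives, for $F,G\in\C((z))$,
\begin{equation}\label{jac}
\begin{split}
(a\la F\ra b)\la G\ra v={}&\sum_{j\ge0}\frac{(-1)^j}{j!}\,a\la F^{(j)}\ra\, b\la z^jG\ra v\\
&-\sum_{j\ge0}\frac1{j!}\,b\la G(z)F^{(j)}(-z)\ra\, a\la z^j\ra v .
\end{split}
\end{equation}
On $V$ the same formula holds with square brackets. Take $G=g$. If $F=f_0$, every outer function on the right lies in $\F$, so $\tO(U)\bullet U\subset\tO(U)$. If $F=g$, the same is true of every term except $a\bullet(b\bullet v)$.

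On a module, the Jacobi identity gives, for $m,\mu\in-\wt a+\Z$,
\begin{equation}\label{comm}
[a_m,b_n]=(a[e^{mz}]b)_{m+n},
\end{equation}
\begin{equation}\label{normal}
\Big(a\Big[\frac{e^{\mu z}}{e^z-1}\Big]b\Big)_n=\sum_{m<\mu}a_mb_{n-m}+\sum_{m\ge\mu}b_{n-m}a_m .
\end{equation}

Let $q=e^{2\pi i\tau}$, and let $\wp(z,\tau)$ be the Weierstrass function of the lattice $\Lambda=2\pi i(\Z+\Z\tau)$. For $0\le\mu<1$, with $m$ running over $\mu+\Z$, put
$$p_\mu=\frac{e^{\mu z}}{e^z-1}-\sum_{m>0}\frac{q^me^{mz}}{1-q^m}+\sum_{m<0}\frac{q^{-m}e^{mz}}{1-q^{-m}} .$$
The function $p_0'+\wp$ does not depend on $z$. The next lemma is Zhu's recursion. We include the proof because no conformal vector is available in Section 3.

\begin{lem}\label{ward}
Let $M$ be a graded $U$-module whose degrees are bounded below and whose homogeneous subspaces are finite-dimensional. Put $Z(u)=\tr_Mo(u)q^H$, and let $\mu+\wt a\in\Z$. If $\mu\ne0$, then $Z(a[p_\mu]b)=0$. If $\mu=0$, then
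$$Z(a[1]b)=Z(a[\wp]b)=0,\qquad Z(a[p_0]b)=\tr_Mo(b)o(a)q^H .$$
\end{lem}

\begin{proof}
We may assume $\wt a+\wt b\in\Z$. Put $A_m=\tr a_mb_{-m}q^H$. By cyclicity, $\tr b_{-m}a_mq^H=q^mA_m$. Hence \eqref{comm} gives $(1-q^m)A_m=Z(a[e^{mz}]b)$, which for $m=0$ reads $Z(a[1]b)=0$. Substituting into the trace of \eqref{normal} gives the assertions about $p_\mu$ and $p_0$. Finally, replace $a$ by $(T+H)a$, whose zero mode vanishes, to obtain $Z(a[p_0']b)=0$.
\end{proof}

\section{The vertex algebra attached to a symplectic point}

We begin with a nonvanishing criterion.

\begin{prop}\label{nonzero}
Let $U\ne0$ be a vertex algebra graded by $\frac1N\Z$, with weights bounded below and finite-dimensional weight spaces. Let $J$ be the span of $C_2(U)$ and all $a_{(-1)}b$ with $\wt a\notin\Z$. If $\dim U/J<\infty$, then $\tO(U)\ne U$.
\end{prop}

\begin{proof}
Let $\theta=(\theta_1,\theta_2)\ne(1,1)$ be a pair of $N$-th roots of unity. There is a unique meromorphic function $P_\theta(z,\tau)$ with multipliers $\theta_1,\theta_2$ under $z\mapsto z+2\pi i$ and $z\mapsto z+2\pi i\tau$, with only simple poles, all on $\Lambda$, and with residue $1$ at $0$. To write it down, put $z_n=z+2\pi in\tau$. If $\theta_1=e^{2\pi i\mu}$ with $0<\mu<1$, then
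$$P_\theta=\sum_{n\in\Z}\theta_2^{-n}\frac{e^{\mu z_n}}{e^{z_n}-1},$$
which equals $p_\mu$ when $\theta_2=1$. If $\theta_1=1$, then
$$P_\theta=g(z)-\frac1{1-\theta_2^{-1}}+\sum_{n>0}\theta_2^{-n}g(z_n)+\sum_{n<0}\theta_2^{-n}(g(z_n)-1).$$
By uniqueness, $SL_2(\Z)$ permutes the $P_\theta$ with weight one, and $\Gamma(N)$ fixes each of them. So the coefficient of $z^{k-1}$ in $P_\theta$ has weight $k$ in the ring $\mathcal O$ of holomorphic modular forms on $\Gamma(N)$. Let $\epsilon:\mathcal O\to\C$ be evaluation at the cusp $0$. The transformation $\tau\mapsto-1/\tau$ takes $P_{(\theta_1,1)}$ to $P_{(1,\theta_1^{\pm1})}$. Therefore $\epsilon$ sends $p_\mu$ to $g$ plus a constant when $\mu\ne0$. It sends $\wp$ to $f_0+\frac1{12}$.

Let $t$ be an indeterminate of degree one, and put
$$Y_t(a,z)=Y\big(e^{tzH}a,(e^{tz}-1)/t\big).$$
Let $\mathcal M$ be the quotient of the graded $\mathcal O[t]$-module $U\otimes\mathcal O[t]$ by the homogeneous elements $\Res_zfY_t(a,z)b$, where $f=p_\mu$ if $\wt a\in-\mu+\Z$ with $\mu\ne0$, and $f\in\{1,\wp\}$ if $\wt a\in\Z$.

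The relations with $f=p_\mu$ and $f=\wp$ express $a_{(-1)}b$ and $a_{(-2)}b$, respectively, through vectors of lower weight in $U$. These vectors $a_{(-1)}b$ and $a_{(-2)}b$ span $J$, because $a_{(-2)}b=(Ta)_{(-1)}b$. By induction on the weight, $\mathcal M$ is finitely generated.

Map $\mathcal O[t]$ to $\C[[q^{1/N}]]$ by $q$-expansion and $t\mapsto1$. This map is injective on homogeneous elements, since modular forms of distinct weights are linearly independent. By Lemma \ref{ward} with $M=U$, the trace $Z$ induces an $\mathcal O[t]$-linear map $\mathcal M\to\C((q^{1/N}))$, and $Z(\one)\ne0$. The annihilator of $\mathcal M$ is a homogeneous ideal, so it is zero.

A finitely generated faithful module has a nonzero fibre at every maximal ideal. Take the fibre at $t=0$ and $\epsilon$. It is a quotient of $U$ in which $a\la f_0\ra b$ vanishes for all $a$ and $b$. For $\wt a\in\Z$ this follows from the relations for $1$ and $\wp$, and for $\wt a\notin\Z$ from the relation for $Ta$. Thus $\tO(U)\ne U$.
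\end{proof}

Write $R=R_V$. This is a finitely generated Poisson algebra with product $a_{(-1)}b$ and bracket $a_{(0)}b$. Its nilradical $\mathfrak n$ is stable under all derivations. Regard $x\in X_V$ as a functional on $R$ and on $V$, with kernels $\m_R$ and $\m$. We call $x$ \emph{symplectic} if the form $B(a,b)=x(\{a,b\})$ is nondegenerate on $\mathfrak t=\m_R/(\m_R^2+\mathfrak n)$. Fix such a point.

\begin{lem}\label{D}
There is $\varphi\in V$ such that $D=L(0)-\varphi_{(0)}$ satisfies $x\circ D=0$ and acts on $\mathfrak t$ as the scalar $\frac12$.
\end{lem}

\begin{proof}
For any $\varphi$ we have
\begin{equation}\label{der}
D(a_{(n)}b)=(Da)_{(n)}b+a_{(n)}Db-(n+1)a_{(n)}b .
\end{equation}
The functional $x\circ L(0)$ is a derivation $R\to\C$ at $x$, and it kills $\mathfrak n$. Since $B$ is nondegenerate, it equals $x\circ\varphi_{(0)}$ for some $\varphi$. Then $x\circ D=0$, so $D$ acts on $\mathfrak t$. Applying $x$ to \eqref{der} with $n=0$ gives $B(Da,b)+B(a,Db)=B(a,b)$. Hence $D-\frac12\in\mathfrak{sp}(\mathfrak t)$.

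Adding an element of $\m_R^2$ to $\varphi$ does not change $x\circ D$. For $a,b,v\in\m_R$ we have $\{ab,v\}\equiv B(b,v)a+B(a,v)b$ modulo $\m_R^2$, and these operators span $\mathfrak{sp}(\mathfrak t)$. So we can arrange that $D=\frac12$ on $\mathfrak t$.
\end{proof}

Choose $k\ge2$ with $\mathfrak n^k=0$, and put $\varepsilon=1/(k+1)$. Give the monomial
$$a^1_{(-n_1-1)}\cdots a^s_{(-n_s-1)}\one\qquad(a^i\in\m,\ n_i\ge0)$$
the order $\sum(n_i+\varepsilon)$. Let $G^p$ be the span of the monomials of order at least $p$. This is a refinement of Li's filtration [L2]. We have
$$G^0=V,\qquad G^\varepsilon=\m,\qquad C_2(V)\subset G^{1+\varepsilon},\qquad G^\varepsilon/G^{2\varepsilon}=\m_R/\m_R^2 .$$

\begin{lem}\label{filt}
We have $(G^p)_{(n)}G^{p'}\subset G^{p+p'-n-1}$ for all $n\in\Z$. The vertex algebra $\gr_GV$ is commutative, and is generated as a differential algebra by $\m_R/\m_R^2$. The elements of $\m_R/\m_R^2$ that come from $\mathfrak n$ are nilpotent in $\gr_GV$, and so are all their derivatives.
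\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{gain}
a_{(n)}u\in G^{p-n-\varepsilon}\qquad(a\in\m,\ n\ge0)
\end{equation}
for every monomial $u$ of order $p$, by induction on its length. Write $u=b_{(-m-1)}u'$. The term $b_{(-m-1)}a_{(n)}u'$ is covered by induction. The commutator contributes multiples of $(a_{(j)}b)_{(l)}u'$ with $j\ge0$ and $l=n-m-1-j$. Split $a_{(j)}b$ according to $V=\C\one\oplus\m$, and use the inductive hypothesis when $l\ge0$. These terms then lie in $G^{(p-m-\varepsilon)-l-1}=G^{p-n-\varepsilon+j}$. This proves \eqref{gain}.

Since $2\varepsilon<1$, the first assertion now holds for the modes of elements of $\m$. The iterate formula extends it to all monomials, by induction on length. By \eqref{gain}, the nonnegative modes of the generators vanish on $\gr_GV$, so $\gr_GV$ is commutative.

If $\nu\in V$ represents an element of $\mathfrak n$, then $(\nu_{(-1)})^k\one\in C_2(V)\subset G^{1+\varepsilon}$, whereas $k\varepsilon<1$. So the symbol of $\nu$ is nilpotent. Finally, the nilradical of a commutative $\C$-algebra is stable under derivations.
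\end{proof}

The products of $V$ extend by continuity to $\widehat V=\varprojlim V/G^p$.

\begin{prop}\label{U}
There is a decomposition $\widehat V=\prod_sU_s$ for which $U=\bigoplus_sU_s$ is a graded vertex algebra satisfying the hypotheses of Proposition \ref{nonzero}.
\end{prop}

\begin{proof}
By \eqref{der}, $D$ preserves the filtration, so it acts on the finite-dimensional spaces $V/G^p$. Choose a $\Q$-linear map $\pi:\C\to\Q$ with $\pi(1)=1$. Give the generalized eigenspace of $D$ with eigenvalue $\lambda$ the weight $\pi(\lambda)$. On $\gr_GV$ the weights add under multiplication, and the derivation raises them by one.

By Lemma \ref{D}, the space $\m_R/\m_R^2$ has a homogeneous basis consisting of vectors $\xi_i$ of weight $\frac12$ and vectors $\nu_l$ that come from $\mathfrak n$. The algebra $\gr_GV$ is generated by these vectors and their derivatives. Only finitely many generators lie below any given weight, and those of nonpositive weight are nilpotent by Lemma \ref{filt}. Hence the weights of $\gr_GV$ lie in some $\frac1N\Z$ and are bounded below, and its weight spaces are finite-dimensional.

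For each $s$, the weight $s$ part of $V/G^p$ therefore stabilizes as $p\to\infty$. Call the limit $U_s$. Then $\widehat V=\prod U_s$, and \eqref{der} gives $(U_s)_{(n)}U_{s'}\subset U_{s+s'-n-1}$. This implies the truncation axiom for $U$. Modulo any $G^p$, Lemma \ref{filt} shows that the sums in the Jacobi identity involve a fixed finite set of terms, independent of the vectors. So that identity passes to $\widehat V$, and $U$ is a vertex algebra.

The filtration is finite on each $U_s$, and $\gr_GU=\gr_GV$. The space $\gr_GJ$ contains the ideal generated by the $\xi_i$ and by all derivatives. The quotient by this ideal is generated by the finitely many nilpotent elements $\nu_l$. Thus $\dim U/J<\infty$.
\end{proof}

We can now prove our first main result.

\begin{thm}\label{support}
Every element of the kernel of $R_V\to\gr A(V)$ vanishes at every symplectic point of $X_V$. If $V$ is quasi-lisse, this kernel is nilpotent, and $X_V=\operatorname{Specm}\gr A(V)$.
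\end{thm}

\begin{proof}
Suppose that $w\in V_d$ lies in $\tO(V)+V_{<d}$, and that $x(w)\ne0$ at a symplectic point $x$. For $v\in\widehat V$, write $v^s$ for its component in $U_s$. For $r\in\Q$, define a linear map $\kappa_r:V\to U$ by $\kappa_r(v)=v^{j+r}$ for $v\in V_j$. The $n$-th product shifts both gradings by $-n-1$, so
$$\kappa_r(a_{(n)}b)=\sum_{r'+r''=r}\kappa_{r'}(a)_{(n)}\kappa_{r''}(b),$$
and the sum is finite. Hence $\kappa_r(\tO(V))\subset\tO(U)$. Applying $\kappa_{s-d}$ to $w$ gives
\begin{equation}\label{low}
w^s\in\tO(U)+U_{<s}\qquad\text{for all }s .
\end{equation}

The operator $w_{(-1)}-x(w)$ maps $G^p$ into $G^{p+\varepsilon}$. So there is $u\in\widehat V$ with $w_{(-1)}u=\one$. Taking components of weight zero, we get
$$\one=\sum_s(w^s)_{(-1)}u^{-s}\equiv\sum_sw^s\bullet u^{-s}\pmod{U_{<0}} .$$
By \eqref{low} and the inclusion $\tO(U)\bullet U\subset\tO(U)$, it follows that $\one\in\tO(U)+U_{<0}$. Then every $v\in U_s$ satisfies $v=\one\bullet v\in\tO(U)+U_{<s}$. Induction on $s$ gives $U=\tO(U)$, which contradicts Propositions \ref{nonzero} and \ref{U}. The kernel is a graded ideal, so the first assertion follows.

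If $X_V$ has finitely many leaves, the bracket has full rank at the general point of each irreducible component. The symplectic points are then dense, which gives the second assertion.
\end{proof}

\section{Rationality and the algebras $A_n(V)$}

We use three known results.
\begin{itemize}
\item A vertex operator algebra is rational if and only if all its $A_n(V)$ are finite-dimensional and semisimple [DLM1, Theorems 4.10 and 4.11].
\item A rational $C_2$-cofinite vertex operator algebra of CFT type is regular [ABD, Theorem 4.5]. Regular algebras are rational [DLM2].
\item A simple, self-contragredient, $\mathbb N$-graded, $C_2$-cofinite vertex operator algebra with semisimple $A(V)$ is rational [Mc, Main Theorem 3].
\end{itemize}

\begin{thm}\label{main}
Let $V$ be quasi-lisse.

(a) $V$ is $C_2$-cofinite if and only if $\dim A(V)<\infty$. In particular, $V$ is rational if and only if it is regular.

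(b) If $V$ is also simple and self-contragredient, the following are equivalent:
\begin{enumerate}
\item[(i)] $A(V)$ is finite-dimensional and semisimple;
\item[(ii)] some $A_n(V)$ is finite-dimensional and semisimple;
\item[(iii)] every $A_n(V)$ is finite-dimensional and semisimple;
\item[(iv)] $V$ is rational and $C_2$-cofinite;
\item[(v)] $V$ is regular.
\end{enumerate}
\end{thm}

\begin{proof}
If $\dim A(V)<\infty$, then $X_V$ is a point by Theorem \ref{support}. Since $R_V$ is finitely generated, it is finite-dimensional. The converse holds because $R_V$ maps onto $\gr A(V)$. The rest of (a) follows from the first two results above.

In (b), (i) implies (iv) by (a) and McRae's theorem. The first two results give (iv)$\Rightarrow$(v)$\Rightarrow$(iii), and (iii)$\Rightarrow$(ii) is trivial. Finally, (ii) implies (i) because $A(V)$ is a quotient of $A_n(V)$.
\end{proof}

The next example is elementary and may be known to experts. It shows that the hypotheses in (b) cannot both be dropped, and that the criterion of [DLM1] cannot be reduced to a fixed $n$ for all $V$.

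\begin{prop}\label{example}
For each $n\ge0$ there is a $C_2$-cofinite vertex operator algebra $V$ of CFT type that is not rational, although $A_0(V),\dots,A_n(V)$ are finite-dimensional and semisimple.
\end{prop}

\begin{proof}
Let $k>n$ and $L=D_{8k}$. The four irreducible $V_L$-modules $V_{L+\lambda}$ have lowest weights $h_\lambda=0,\frac12,k,k$. Let $\sigma$ be a spinor class. Then $|h_\lambda-h_{\lambda+\sigma}|\ge k-\frac12>n$ for every $\lambda$.

Put $I=V_{L+\sigma}$. In the lattice algebra $V_L\oplus I$, replace all products of two elements of $I$ by zero. The result is a $C_2$-cofinite vertex operator algebra $V$ of CFT type. The ideal $I$ has no complement, since a complement would contain $\one$. So $V$ is not rational.

Let $M$ be an admissible $V$-module and let $j\le n$. Decompose $M=\bigoplus M^\lambda$ into $V_L$-isotypic components. These are distinguished by the Heisenberg zero modes, so $M(j)$ decomposes accordingly. The space $M(j)\cap M^\lambda$ is killed by every mode of $V_L$ that lowers degrees by more than $n$. By [DLM1, Proposition 3.4], its $L(0)$-eigenvalues lie in $[h_\lambda,h_\lambda+n]$. For $u\in I$, the operator $o(u)$ commutes with $L(0)$ and maps $M(j)\cap M^\lambda$ into $M(j)\cap M^{\lambda+\sigma}$. Hence $o(u)=0$ on $M(j)$.

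Now take the least $j$ with $A_j(V)=A_n(V)$. By [DLM1, Theorem 4.1], the regular $A_j(V)$-module is the degree $j$ part of an admissible module. So $I$ maps to zero in $A_n(V)$. Thus $A_n(V)$ is a quotient of the finite-dimensional semisimple algebra $A_n(V_L)$, and so are the lower algebras.
\end{proof}

\section{The trace functions}

From now on we assume nothing about $X_V$. Suppose that $A(V)$ is finite-dimensional and semisimple. Let $W_j$ be the irreducible admissible modules, with lowest weights $h_j$. Put $\lambda_j=h_j-c/24$ and
$$Z_j(v,\tau)=\tr_{W_j}o(v)q^{L(0)-c/24}.$$

Fix homogeneous strong generators $a^1,\dots,a^r$ of positive weight. Define a norm on $V$ by letting $|v|$ be the infimum of $\sum|c_\alpha|$ over all expressions of $v$ as a combination $\sum c_\alpha v_\alpha$ of monomials $a^{i_1}_{-n_1}\cdots a^{i_s}_{-n_s}\one$ with all $n_j\ge1$. Put $\|f\|=\max_{|z|=1}|f(z)|$.

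The symbol $E(d)$ stands for a bound $\exp((d+2)^A)$. The constant $A$ may change from line to line, but it never depends on $d$. By Proposition \ref{bounds} in the Appendix, the $W_j$ are ordinary modules, and for $v\in V_{\le d}$
\begin{equation}\label{est1}
|\tr_{W_j(n)}o(v)|\le E(d)\,e^{C\sqrt n}\,|v| ,
\end{equation}
\begin{equation}\label{est2}
|a[f]v|\le E(d)\,\|f\|\,|v| .
\end{equation}
In \eqref{est2} the vector $a$ is fixed, and $f$ is any function that is holomorphic on $|z|\le1$ except for at most a simple pole at $0$.

Put $\partial=q\,d/dq$ and $h(\tau)=(1+|\tau|^2)/\operatorname{Im}\tau$. A \emph{block} is a linear map $S$ from $V$ to holomorphic functions on the upper half plane such that:
\begin{enumerate}
\item[(B1)] $S(a[f]b,\tau)=0$ whenever $f$ is elliptic for $\Lambda$ with poles only on $\Lambda$;
\item[(B2)] $\partial S(v,\tau)=S(\tw[p_0]v,\tau)$;
\item[(B3)] for some constant $K$, $|S(v,\tau)|\le E(d)e^{Kh(\tau)}|v|$ for all $d$ and all $v\in V_{\le d}$.
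\end{enumerate}
Let $J_\gamma(\tau)$ be the usual automorphy factor of $\gamma\in SL_2(\Z)$, and set
$$(S|\gamma)(v,\tau)=S\big(J_\gamma(\tau)^{-L[0]}v,\gamma\tau\big).$$

\begin{lem}\label{blocks}
Each $Z_j$ is a block, and the space of blocks is stable under $SL_2(\Z)$.
\end{lem}

\begin{proof}
Write $y=\operatorname{Im}\tau$, and note that $h(\tau)\ge\max(2,|\tau|,1/y)$. We have $\sum_ne^{C\sqrt n-2\pi ny}\le e^{K(1+1/y)}$ for some $K$. Together with \eqref{est1}, this gives convergence and (B3) for $Z_j$. Lemma \ref{ward} gives (B1) and (B2).

Condition (B1) is invariant under rescaling the lattice. On vectors of $L[0]$-weight $k$, condition (B2) says that the Serre derivative of $S(v)$ equals $S(L[-2]v)$ plus a combination of the $S(L[2l-2]v)$, $l\ge2$, with coefficients that are modular forms of weight $2l$. This condition is also invariant, as in [Z, Theorem 5.1.1].

For (B3), note that $h(\gamma\tau)\le C_\gamma h(\tau)$, because $h$ is twice the hyperbolic cosine of the distance to $i$. The operator $L[0]=\tw[z]$ is diagonalizable on $V_{\le d}$, with eigenvalues among $0,\dots,d$. By \eqref{est2} and Lagrange interpolation, its spectral projections have norm at most $E(d)$. Finally, $|J_\gamma(\tau)|^{-k}\le h(\tau)^d\le d!\,e^{h(\tau)}$ for $0\le k\le d$.
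\end{proof}

For a block $S$, let $m_d(y)$ be the supremum of $|S(v,iy)|$ over $v\in V_{\le d}$ with $|v|\le1$. Choose $e_j\in V$ representing the central idempotent of $A(V)$ that belongs to $W_j$, in such a way that $\sum e_j=\one$.

\begin{lem}\label{ode}
There are constants $N$ and $A$, independent of $S$, such that for $y\ge1$ and $v\in V_{\le d}$
$$|(\partial-\lambda_j)S(e_j*v,iy)|\le e^{-2\pi y}\exp((d+2)^A)\,m_{d+N}(y)\,|v| .$$
Moreover, for each $u\in O(V)$ there is $d$ with $S(u,iy)=O(e^{-2\pi y}m_d(y))$.
\end{lem}

\begin{proof}
Let $f\in\F$. The maximum principle and the Schwarz lemma give $|f(z)|\le\|f\|e^{1-|\operatorname{Re}z|}$ for $|\operatorname{Re}z|\ge1$. So $f^\tau=\sum_nf(z+2\pi in\tau)$ is elliptic. For $\tau=iy$, the difference $f-f^\tau$ is holomorphic on $|z|\le1$, with norm at most $Ce^{-2\pi y}\|f\|$. By (B1) we have $S(a[f]v)=S(a[f-f^\tau]v)$. Hence, for fixed $a$, \eqref{est2} gives
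\begin{equation}\label{small}
|S(a[f]v,iy)|\le e^{-2\pi y}E(d)\,\|f\|\,m_{d+N}(y)\,|v| .
\end{equation}
This proves the second assertion.

Write $\approx$ for equality up to an error of the size allowed in the first assertion. Apply \eqref{jac} with square brackets, with $a$ and $b$ fixed, $G=g$, and $F\in\{f_0,g\}$. Only terms with $j\le d+N$ occur. Cauchy's estimate gives $\|F^{(j)}\|/j!\le C^{j+1}$, and \eqref{est2} bounds the inner vectors. So \eqref{small} yields
$$S((a[f_0]b)*v)\approx0,\qquad S((a*b)*v)\approx S(a*(b*v)) .$$
The function $p_0-g+1$ is holomorphic on $|z|\le1$ with norm $O(e^{-2\pi y})$. Also, $\tw*e_j-\lambda_je_j$ is a fixed finite sum of vectors $a[f_0]b$. By (B1) and (B2), we conclude that
$$\partial S(e_j*v)\approx S(\tw*(e_j*v))\approx S((\tw*e_j)*v)\approx\lambda_jS(e_j*v).\qedhere$$
\end{proof}

\begin{thm}\label{modular}
Let $V$ be finitely strongly generated of CFT type, with $A(V)$ finite-dimensional and semisimple. Then the $Z_j$ converge on the upper half plane and span the space of blocks. In particular, there are constants $\rho_{jl}(\gamma)$ such that
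$$Z_j(v,\gamma\tau)=J_\gamma(\tau)^k\sum_l\rho_{jl}(\gamma)Z_l(v,\tau)$$
for all $\gamma\in SL_2(\Z)$ and all $v$ of $L[0]$-weight $k$.
\end{thm}

\begin{proof}
Let $S$ be a block. Put $\ell_j=2\pi\operatorname{Re}\lambda_j$ and
$$\beta(d,\sigma)=\sup_{y\ge1}e^{\sigma y}m_d(y).$$
Say that $S$ has \emph{order} $\sigma$ if $\beta(d,\sigma)\le E(d)$. By \eqref{est1}, $Z_j$ has order $\ell_j$. By (B3), $S$ has some order $\sigma_0$, and we may choose $\sigma_0$ so that $\sigma_0+2\pi\Z$ contains no $\ell_j$. From now on $\sigma\in\sigma_0+2\pi\Z$.

Suppose that $S$ has order $\sigma$, and put $z_j(y)=S(e_j*v,iy)$ for $v\in V_{\le d}$. Then $S(v,iy)=\sum z_j(y)$. By Lemma \ref{ode},
\begin{equation}\label{scalar}
|z_j'+2\pi\lambda_jz_j|\le e^{-(\sigma+2\pi)y}E(d)\,\beta(d+N,\sigma)\,|v| .
\end{equation}
If $\ell_j<\sigma+2\pi$, the limit $t_j(v)=\lim_{y\to\infty}e^{2\pi\lambda_jy}z_j(y)$ therefore exists. It is zero if $\ell_j<\sigma$.

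By the second part of Lemma \ref{ode}, $t_j$ vanishes on $O(V)$ and satisfies $t_j(e_j*v)=t_j(v)$. It also vanishes on commutators, by (B1) and the congruence
$$e_j*(a*b-b*a)\equiv(e_j*a)[1]b\pmod{O(V)} .$$
Hence $t_j(v)=c_j\tr_{W_j(0)}o(v)$ for some constant $c_j$. Subtract $\sum c_jZ_j$ from $S$, where the sum is over those $j$ with $\sigma<\ell_j<\sigma+2\pi$. The new block still has order $\sigma$, and all its $t_j$ vanish.

Now integrate \eqref{scalar} for the new block. Integrate from $\infty$ when $\ell_j<\sigma+2\pi$, and from $1$ otherwise. In the second case use $e^\sigma|z_j(1)|\le E(d)\beta(d+N,\sigma)|v|$. The numbers $|\ell_j-\sigma-2\pi|$ are bounded away from zero, so
\begin{equation}\label{step}
\beta(d,\sigma+2\pi)\le\exp((d+2)^{A_0})\,\beta(d+N,\sigma),
\end{equation}
where $A_0$ and $N$ do not depend on $\sigma$ or on the block. In particular, the new block has order $\sigma+2\pi$.

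After finitely many such steps we reach a block $S'$, differing from $S$ by a combination of the $Z_j$, whose order $\sigma$ exceeds every $\ell_j$. No further subtraction is needed, and \eqref{step} can be iterated for $S'$. For $k\ge1$ this gives $\beta(d,\sigma+2\pi k)\le\exp(C_dk^{A+1})$, with suitable $A$ and $C_d$. Take $k=\lfloor(y/C_d)^{1/A}\rfloor$. We find that
$$S'(v,iy)=O\big(\exp(-y^{1+\delta})\big)\qquad\text{for }0<\delta<1/A .$$
By (B3) and Lemma \ref{PL} in the Appendix, $S'=0$. The last assertion follows from Lemma \ref{blocks}.
\end{proof}

\section{Holomorphic vertex operator algebras}

If $V$ is holomorphic, then $A(V)=\C$, and we assume only this equality. Then $\omega$ acts as zero on the lowest degree of every admissible module, so every nonzero submodule of $V$ contains $\one$. Thus $V$ is simple, and by Zhu's correspondence it is isomorphic to its contragredient. Let $(\ ,\ )$ be the invariant form with $(\one,\one)=1$.

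Write $Z$ for the trace function of $V$. By Theorem \ref{modular}, $Z|\gamma=\chi(\gamma)Z$ for a character $\chi$ of $SL_2(\Z)$. In particular $\chi^{12}=1$, and $c$ is an even integer.

\begin{prop}\label{degree}
If $n\ge1$ and $(R_V/\omega R_V)_n\ne0$, then $n\le1+3c/8$.
\end{prop}

\begin{proof}
Choose a nonzero $w\in V_n$ orthogonal to $C_2(V)+L(-2)V$. This space contains $L(-k)V$ for all $k\ge1$. So $w$ is primary, and it has $L[0]$-weight $n$. We claim that
\begin{equation}\label{vanish}
(u',Y(w,z)u)=0\qquad\text{if }\wt u+\wt u'<n .
\end{equation}
Indeed, by skew symmetry and invariance, the left side is a combination of numbers $(a_{(l)}b,w)$, where $a$ and $b$ arise from $u$ and $u'$ by applying powers of $L(1)$. For $a_{(l)}b$ to have weight $n$ we need $l\le-2$, and then $a_{(l)}b\in C_2(V)$.

Choose $w'$ of $L[0]$-weight $n$ with $(w,w')\ne0$, and define
$$\Phi(z,\tau)=\sum_{j=1}^{2n-1}\frac1{j!}\,Z(w[z^j]w',\tau)\,\wp^{(j)}(z,\tau).$$
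This function is elliptic in $z$, and it has weight $2n+1$ and character $\chi$. We have $w[z^{2n-1}]w'=(-1)^n(w,w')\one$. So for general $\tau$, the only pole of $\Phi$ modulo $\Lambda$ has order exactly $2n+1$.

For $j\ge1$ and $|q|<|e^z|<1$ we have $\wp^{(j)}=\sum_{m\ne0}m^{j+1}e^{mz}/(1-q^m)$. Using \eqref{comm} and $Z(w[1]w')=0$, we obtain
$$\Phi=\sum_{m\ne0}\frac{mQ_me^{mz}}{1-q^m},\qquad Q_m=\tr_V[w_m,w'_{-m}]\,q^{L(0)-c/24}.$$
By \eqref{vanish}, the trace of $[w_m,w'_{-m}]$ on $V_k$ is zero if $2k+|m|<n$. So $Q_m$ has order at least $(n-|m|)/2-c/24$ in $q$.

Consider the $l$-th derivative $\Phi^{(l)}$ with respect to $z$ at the three half periods. At $z=\pi i\tau$ and $z=\pi i(\tau+1)$, the factor $e^{mz}/(1-q^m)$ has order $|m|/2$. So $\Phi^{(l)}$ has order at least $n/2-c/24$ at these two points. At $z=\pi i$ it has order at least $-c/24$.

The product of the three values is a modular form for $SL_2(\Z)$ of weight $3(2n+1+l)$ and character $\chi^3$. It is holomorphic on the upper half plane and has order at least $n-c/8$ at the cusp. By the valence formula, it vanishes whenever $n-c/8>(2n+1+l)/4$, that is, whenever $l<2n-1-c/2$. In that case one factor vanishes identically. Then all three do, because $SL_2(\Z)$ permutes the half periods transitively.

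Thus $\Phi$ vanishes to order at least $2n-1-c/2$ at each half period. An elliptic function has as many zeros as poles, so $3(2n-1-c/2)\le2n+1$. This is the stated bound.
\end{proof}

\begin{thm}\label{holo}
Let $V$ be finitely strongly generated of CFT type with $A(V)=\C$; for instance, let $V$ be holomorphic. Then $V$ is $C_2$-cofinite and regular.
\end{thm}

\begin{proof}
The algebra $V\otimes V$ satisfies the same hypotheses, since $A(V\otimes V)=A(V)\otimes A(V)$ [DMZ]. Its $C_2$-algebra is $R_V\otimes R_V$. By Proposition \ref{degree}, the quotient of $R_V\otimes R_V$ by one homogeneous element of positive degree is finite-dimensional. Krull's principal ideal theorem gives $2\dim X_V\le1$. So $X_V$ is a point and $V$ is $C_2$-cofinite. Regularity follows from Theorem \ref{main}(b).
\end{proof}

\section{Appendix}

We prove the estimates used in Section 5. Let $\Delta$ be the largest weight of the generators $a^i$. Let $M$ be an admissible module generated by a finite-dimensional $M(0)$, and fix a basis of $M(0)$.

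A \emph{letter} is a mode $a^i_m$, and its \emph{size} is $\wt a^i$. The size of a product of letters is the sum of their sizes. A \emph{word} is a product of letters with negative indices, applied to a basis vector of $M(0)$. For $\rho\ge1$, let $\|u\|_\rho$ be the infimum of $\sum|c_\alpha|\rho^{\operatorname{size}u_\alpha}$ over all expressions $u=\sum c_\alpha u_\alpha$ in words.

\begin{lem}\label{letters}
The words span $M$, and $\dim M(n)\le Ce^{C\sqrt n}$. There is a constant $C$ with the following property. If $N\ge2$ and $\rho=N^C$, then every letter that maps $M(n)$ to $M(n')$, with $n,n'\le N$, has $\|\cdot\|_\rho$-norm at most $2\rho^\Delta$ there.
\end{lem}

\begin{proof}
We consider only operators between degrees at most $N$.

\emph{Step 1.} For fixed $v\in V_{\le d}$, each mode of $v$ is a combination of products of letters of size at most $d$ that pass only through degrees at most $N$. The absolute values of the coefficients have sum $O(N^d)$.

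This follows by induction on $d$. Strong generation gives
$$V_d=\sum_ia^i_{(-1)}V_{d-\wt a^i}+L(-1)V_{d-1}\qquad(d\ge1).$$
We have $(L(-1)b)_n=-(n+\wt b)b_n$. The vector $a_{(-1)}b$ equals $a[1/(e^z-1)]b$ up to lower weights. To the latter apply \eqref{normal} with $\mu=0$. That formula has at most $2N+1$ nonzero terms, and in each of them the intermediate degree is at most the initial or the final degree.

Apply this to the finitely many vectors $a^i_{(l)}a^j$ with $l\ge0$. For $|m|\le N$, the commutator $[a^i_m,a^j_{m'}]$ is then a combination of such products, of size at most $\wt a^i+\wt a^j-1$ and with coefficient sum $O(N^{4\Delta})$.

\emph{Step 2.} Let $u$ be a word and $a_m$ a letter, of total size $W$. We claim that $a_mu$ is a combination $\sum c_\alpha u_\alpha$ of words of size at most $W$ with $\sum|c_\alpha|\rho^{\operatorname{size}u_\alpha}\le2\rho^W$.

We use induction on $W$. The claim is trivial for $m<0$. For $m\ge0$, move $a_m$ to the right. The term in which it reaches $M(0)$ contributes $O(\rho^{W-1})$. There are at most $N$ commutator terms. Expand each of them by Step 1. Each resulting product has at most $2\Delta$ letters, and the total size is at most $W-1$, so the inductive hypothesis applies to these letters one at a time. The total contribution is $O(N^{4\Delta+1}\rho^{W-1})$, with a constant independent of $W$ and $N$. For large $C$ it is at most $\rho^W$.

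This proves the bound on the norm, and shows that the words span a submodule, which must be $M$. Steps 1 and 2 also show that the letters in a word commute modulo words of smaller size. So the ordered words span $M$. Their number in degree $n$ is $\dim M(0)$ times the number of $r$-coloured partitions of $n$, which is at most $Ce^{C\sqrt n}$.
\end{proof}

\begin{prop}\label{bounds}
The estimate \eqref{est1} holds with $M$ in place of $W_j$, and the estimate \eqref{est2} holds.
\end{prop}

\begin{proof}
Let $v=a^{i_1}_{-n_1}\cdots a^{i_s}_{-n_s}\one$ be a monomial of weight $d$, so that $s\le d$. Consider a mode of $v$ between degrees at most $n$. Write $v=a_{(l)}u$ with $l=\wt a-1-n_1$, and use
$$(a_{(l)}u)_{(k)}=\sum_{j\ge0}(-1)^j\binom lj\big(a_{(l-j)}u_{(k+j)}-(-1)^lu_{(l+k-j)}a_{(j)}\big).$$
The intermediate degrees are at most $n+\Delta$, only terms with $j\le n+\Delta$ occur, and $|\binom lj|\le2^\Delta(j+1)^{n_1}$. Repeating this $s$ times writes the mode as a combination of products of $s$ letters. These pass through degrees at most $N=n+\Delta d+2$, and the coefficient sum is at most $(n+d+2)^{Cd}$. By Lemma \ref{letters} for this $N$, the mode has norm at most $(n+d+2)^{C'd}$.

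A trace is bounded by the dimension times the norm, and $(n+d+2)^{C'd}\le E(d)e^{\sqrt n}$. This gives \eqref{est1} for monomials, and hence for all $v$.

Now take $M=V$, and fix a homogeneous $a$. On $V_{\le N}$ we have $|u|\le\|u\|_\rho\le\rho^{\Delta N}|u|$. By the first paragraph, the modes $a_{(l)}$ with $l\ge-1$ have $|\cdot|$-norm at most $E(d)$ on $V_{\le d}$. On this space
$$a[f]=\sum_{l=-1}^{d+\wt a}c_la_{(l)},\qquad c_l=\Res_z\frac{f(z)e^{z\wt a}}{(e^z-1)^{l+1}},$$
and $|c_l|\le C^{l+2}\|f\|$. This proves \eqref{est2}.
\end{proof}

\begin{lem}\label{PL}
Let $F$ be holomorphic on the upper half plane, with $|F(\tau)|\le Ce^{Kh(\tau)}$. If $F(iy)=O(\exp(-y^{1+\delta}))$ as $y\to\infty$ for some $\delta>0$, then $F=0$.
\end{lem}

\begin{proof}
Choose $\alpha$ and $\theta$ with $1<\alpha<\min(2,1+\delta)$ and $\pi/(2\alpha)<\theta<\pi/2$. On the sector $|\arg u|\le\theta$, the function $F(i+iu)$ is of exponential type. For $t\ge1$ put $F_t(u)=F(i+iu)e^{tu^\alpha}$.

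Since $\cos(\alpha\theta)<0$, the function $F_t$ is bounded on the two boundary rays by a constant $C'$ independent of $t$. It is also bounded on the positive real axis. Its order of growth is at most $\alpha<\pi/\theta$, so the Phragm\'en--Lindel\"of principle shows that it is bounded on each half of the sector. A second application gives $|F_t|\le C'$ on the whole sector. Letting $t\to\infty$ with $u>0$ fixed gives $F(i+iu)=0$.
\end{proof}

\end{document}
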